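\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}
\def\e{\epsilon}\def\BB{\mathfrak B}\def\mm{\mathfrak m}
\def\cF{\mathcal F}\def\cK{\mathcal K}\def\cS{\mathcal S}\def\cQ{\mathcal Q}
\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cJ{\mathcal J}\def\cL{\mathcal L}
\def\Op{\operatorname{Op}}\def\Tr{\operatorname{Tr}}\def\Im{\operatorname{Im}}
\def\HS{{\rm HS}}\def\lo{{\rm lo}}\def\hi{{\rm hi}}
\def\la{\langle}\def\ra{\rangle}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title{The kinetic limit of the Peierls--Onsager dynamics\\ in a long-range random magnetic field}
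\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the kinetic equation of a two-dimensional Bloch electron in a weak magnetic field $\e B(x)+\e^2b$, where $B$ is a stationary Gaussian field which fluctuates on the scale of the lattice and has no stationary vector potential. The total scattering rate in such a field is infinite. We prove that, on space and time scales $\e^{-2}$, the Peierls--Onsager dynamics converges in probability, for all kinetic times, to a linear Boltzmann equation without angular cut-off. The singular part of the collision operator is universal: it generates a Cauchy process along the Fermi curves. The result also holds for an isolated simple band of a periodic Schr\"odinger operator.
\end{abstract}

\tableofcontents

\section{Introduction}

Bloch--Floquet theory describes an electron in a crystal by band functions $h(k)$. The Peierls--Onsager substitution accounts for a weak magnetic field by attaching to each hopping amplitude of a band the line integral of the vector potential, as a phase. For a slowly varying field this leads to the familiar picture of a quasi-momentum driven along a Fermi curve by the Lorentz force. Cornean, Helffer and Purice \cite{CHP} have justified the substitution for fields which neither decay nor vary slowly. Our purpose is to find out how the electron actually moves in a typical field of this kind.

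\subsection{The Peierls--Onsager dynamics at long times}

Let the field be $\e B(x)$, with $B$ centred, stationary and correlated over distances of order one. The Lorentz force averages out, and the velocity is expected to change only after a time of order $\e^{-2}$. On this scale one expects a Boltzmann equation.

The obstacle is the long-range character of the perturbation. The flux of $B$ through a disc of radius $R$ is of order $R$, so the vector potential cannot be chosen stationary. The Born rate for a deflection by a small angle $\vartheta$ behaves like $\e^2\vartheta^{-2}$, and its integral diverges. The phase of the wave function is therefore lost long before the velocity has changed, and there is no finite self-energy around which to expand.

\subsection{A short account of earlier work}

Effective Hamiltonians for Bloch electrons in weak magnetic fields were constructed in \cite{HS,N91}, and dynamical results for slowly varying fields were obtained in \cite{PST}. Without slow variation, the comparison of evolutions in \cite{CHP} has an error $\e+(1+|t|)^3\e^2$, which is small for $|t|\ll\e^{-2/3}$. The effective Hamiltonian found there is a matrix with Peierls phases, plus a correction of order $\e$ that is linear in the field.

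In physics, transport in a random magnetic field is a standard model of the half-filled Landau level \cite{HLR}. Aronov, Mirlin and W\"olfle \cite{AMW} pointed out that the transport time is finite although the total scattering rate diverges. The rigorous theory of such fields has concentrated on spectral questions, such as Wegner estimates and localization \cite{EH}.

For weak short-range random potentials, the linear Boltzmann equation was derived by Spohn \cite{Sp} for short kinetic times and by Erd\H{o}s and Yau \cite{EY} for all kinetic times; see \cite{Ch} for the lattice. Diffusive times were reached in \cite{ESY}, and by resolvent methods by Black, Drogin and Hern\'andez \cite{BDH}. In all these works the total scattering rate is finite. Gomez \cite{Go} obtained singular collision kernels for potentials that are random in time as well as in space, a setting in which repeated visits to the same place are not an issue.

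\subsection{What is new}

Theorem \ref{T-main} is, to our knowledge, the first derivation of a kinetic equation from quantum dynamics in a static medium with infinite total scattering rate. It holds for all kinetic times and in probability, not only on average. A mean field $\e^2b$ is allowed, so the cyclotron period is comparable to the transport time. The limit is nevertheless Markovian and shows no trace of Landau quantization. The theorem also shows how far the bare substitution can be trusted. The Peierls phases alone determine the singular part of the collision operator, while the correction of order $\e$ contributes to the regular part at leading order.

We split the field into independent pieces of wavelength $R=1,2,4,\dots$ and use three observations.
\begin{itemize}
\item At wavelength $R$ the field has size $R^{-1}$ and its potential has size $1$. Hence the second-order contribution to the force is $O(\e^2)$ for every $R$, although the effect on the wave function is large. With a Morawetz inequality \cite{Mo}, this gives local smoothing up to the kinetic time.
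\item The force due to long wavelengths can be estimated in Hilbert--Schmidt norm on times slightly shorter than $\e^{-2}$, during which the particle cannot return to its starting point.
\item For short wavelengths, returns at kinetic times must be excluded. Here the divergence helps: a single intermediate wavelength damps the returning amplitude at a rate much larger than $\e^2$.
\end{itemize}
From \cite{BDH} we borrow the use of the non-commutative Khintchine inequality for resolvent bounds, and the idea of combining an $\ell^4$ estimate with Gaussian concentration and a self-consistent equation. Lemma \ref{L-av} is a quantum form of velocity averaging \cite{GLPS}.

We treat Gaussian fields, one band, dimension two and mixed initial states. Our result for Schr\"odinger operators needs a global gap, which is more restrictive than the spectral hypothesis of \cite{CHP}.

\subsection{Plan of the paper}

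Section \ref{S-2} contains the hypotheses and the results. The a priori estimates are proved in Section \ref{S-3}. Section \ref{S-4} deals with long wavelengths, and Section \ref{S-5} with the Green function at short distances. The main theorem is proved in Section \ref{S-6} and transferred to Schr\"odinger operators in Section \ref{S-7}. Two appendices treat the Gaussian tools and the limit equation.

\section{The setting and the main results}\label{S-2}

\subsection{Notation}

We put $\T^2=\R^2/2\pi\Z^2$, $\la x\ra=(1+|x|^2)^{1/2}$, $\alpha\wedge\beta=\alpha_1\beta_2-\alpha_2\beta_1$ and $q^\perp=(-q_2,q_1)$. An event is \emph{overwhelming} if its probability is $1-O(\e^n)$ for every $n$. We write $X\prec Y$ if $\{X\le\e^{-\tau}Y\}$ is overwhelming for every $\tau>0$, and $O_\prec(Y)$ for an operator of norm $\prec Y$. A quantity is \emph{negligible} if it is $\prec\e^n$ for every $n$.

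All such statements are uniform in the parameters, so they hold simultaneously for polynomially many values of these. All our random variables have $n$-th moments $O(\e^{-Cn})$. Hence $\prec$ is preserved by conditional expectations.

\subsection{The Hamiltonian}

Let $\BB=\partial_1\mathsf A_2-\partial_2\mathsf A_1$ be a smooth magnetic field on $\R^2$ and $\Lambda(x,x')=\exp(i\int_{[x',x]}\mathsf A)$. A symbol $a(x,k)=\sum_{\beta\in\Z^2}a_\beta(x)e^{-ik\cdot\beta}$ defines an operator on $\ell^2(\Z^2)$ by
\[
\Op(a)(x,x')=\Lambda(x,x')\,a_{x-x'}\big(\tfrac{x+x'}2\big).
\]
We put $U_\beta=\Op(e^{-ik\cdot\beta})$ and $\Op_\e(a)=\Op(a(\e^2\cdot,\cdot))$.

\begin{hypothesis}\label{H-1}
With $\tilde\BB=\BB(\frac{x+x'}2+\cdot)$, the Hamiltonian is the Hermitian matrix
\begin{equation}\label{F-H}
H(x,x')=\Lambda(x,x')\Big(h_{x-x'}+\mu_{x-x'}[\tilde\BB]+\nu_{x-x'}[\tilde\BB,\tilde\BB]\Big).
\end{equation}
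Here $\mu_\beta$ is linear and $\nu_\beta$ is bilinear for the norm $\sup_ze^{-c|z|}(|g(z)|+|\nabla g(z)|)$, and $|h_\beta|+\|\mu_\beta\|+\|\nu_\beta\|\le Ce^{-c|\beta|}$ for some $c>0$.
\end{hypothesis}

The bare Peierls--Onsager substitution is the case $\mu=\nu=0$. The band function $h(k)=\sum h_\beta e^{-ik\cdot\beta}$ is real analytic. Let $v=\nabla h$ and $\cF_E=h^{-1}(E)\subset\T^2$. The vector field $\partial_\cF=v_2\partial_{k_1}-v_1\partial_{k_2}$ is tangent to the Fermi curves $\cF_E$.

\begin{hypothesis}\label{H-2}
$I$ is an open interval such that, for $E\in I$, the velocity $v$ does not vanish on $\cF_E$, the set $\cF_E$ contains no line segment, and $\cF_E\cap(\cF_E+q)$ is finite for every $q\in\T^2\setminus\{0\}$.
\end{hypothesis}

By analyticity, the last two conditions hold whenever $\cF_E$ is a single regular contractible curve. We put $\cD=C_c^\infty(\R^2\times h^{-1}(I))$.

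\subsection{The magnetic field}

\begin{hypothesis}\label{H-3}
$\BB=\e B+\e^2b$, where $b\in\R$ and $B=\varphi*\xi$. Here $\xi$ is white noise on $\R^2$ and $\varphi$ is a real Schwartz function. The spectral density $S=|\hat\varphi|^2$ satisfies $S(0)>0$.
\end{hypothesis}

Almost surely, $B$ and $\nabla B$ grow at most logarithmically. Thus $H$ is essentially self-adjoint on finitely supported sequences. For $q\in\R^2\setminus\{0\}$ define the scattering amplitude
\[
\mm(k,q)=\frac{i}{|q|^2}\;q\wedge\int_0^1v(k+tq)\,dt+\sum_\beta e^{-i\beta\cdot(k+q/2)}\mu_\beta[e^{iq\cdot}].
\]
To first order, the field $e^{iq\cdot x}$, in the Coulomb gauge, adds to $H$ the operator $e^{ik\cdot x}\mapsto\mm(k,q)e^{i(k+q)\cdot x}$. In particular $\mm(k+q,-q)=\overline{\mm(k,q)}$. For $a\in\cD$ put
\begin{gather}
\cQ a(X,k)=\frac1{2\pi}\,{\rm p.v.}\!\int_{\R^2}S(q)|\mm(k,q)|^2\big(a(X,k+q)-a(X,k)\big)\,\delta\big(h(k+q)-h(k)\big)\,dq,\label{F-Q}\\
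\cB a=v\cdot\nabla_Xa+b\,\partial_\cF a+\cQ a.\nonumber
\end{gather}
Scalar products of symbols refer to the measure $(2\pi)^{-2}dX\,dk$.

\begin{proposition}\label{P-B}
On each Fermi curve, $\cQ=-\frac12S(0)\,|\partial_\cF|$ plus an operator with smooth kernel. The operator $\cB$ maps $\cD$ into itself, and its closure generates a contraction semigroup on $L^2(\R^2\times h^{-1}(I))$.
\end{proposition}

\subsection{The main results}

\begin{theorem}\label{T-main}
Assume Hypotheses \ref{H-1}--\ref{H-3}. For all $a,f\in\cD$ and $T>0$,
\[
\lim_{\e\to0}\ \E\sup_{0\le t\le T}\Big|\e^4\Tr\Big(\Op_\e(a)^*\,e^{-itH/\e^2}\Op_\e(f)\,e^{itH/\e^2}\Big)-\la e^{t\cB}a,f\ra\Big|=0.
\]
\end{theorem}

In other words, an electron gas with initial phase-space density $f$ has, at time $t\e^{-2}$, the density $f_t$ which solves
\[
\partial_tf_t+v\cdot\nabla_Xf_t+b\,\partial_\cF f_t=\cQ f_t .
\]

\begin{remark}
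The theorem covers the random flux model, that is, nearest-neighbour hopping with independent Gaussian plaquette fluxes, at all energies of the open band except its centre. Indeed, take $S(q)=\chi(q)^2\prod_j{\rm sinc}^{-2}(q_j/2)$, with $\chi\in C_c^\infty((-2\pi,2\pi)^2)$ even and $\sum_n\chi(q+2\pi n)^2=1$.

The term $\nu$ does not affect the limit, but $\mu$ does. For instance, the on-site term $\mu_0[g]=g(0)$ adds $1$ to $|\mm|^2$.
\end{remark}

Now let $\mathsf H=(-i\nabla-\mathsf A)^2+V_{\rm per}$ on $L^2(\R^2)$, with $V_{\rm per}$ real, smooth and $\Z^2$-periodic. Let $h$ be a simple Bloch eigenvalue of $-\Delta+V_{\rm per}$ whose range is separated from the rest of the spectrum. Let $\Psi_k$ be its Bloch waves, normalized in the unit cell. The band has an exponentially decaying Wannier function $\phi_W$ with orthonormal translates \cite{N83}. Put $\cJ_0\delta_x=\Lambda(\cdot,x)\phi_W(\cdot-x)$.

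\begin{theorem}\label{T-Sch}
Under Hypotheses \ref{H-2} and \ref{H-3}, Theorem \ref{T-main} remains true with $H$ replaced by $\mathsf H$ and $\Op_\e(\cdot)$ by $\cJ_0\Op_\e(\cdot)\cJ_0^*$. In \eqref{F-Q} one takes
\[
|\mm(k,q)|=2|q|^{-2}\Big|\int_{[0,1]^2}\overline{\Psi_{k+q}(z)}\,e^{iq\cdot z}\,q^\perp\cdot\nabla\Psi_k(z)\,dz\Big|.
\]
\end{theorem}

\section{A priori estimates in the random field}\label{S-3}

In Sections \ref{S-3}--\ref{S-5} the energy $E$ lies in a fixed compact subset of $I$, and $G(z)=(H-z)^{-1}$.

\subsection{Decomposition of the field}

Choose smooth radial functions $\chi_R$, $R=1,2,4,\dots$, with $\sum\chi_R^2=1$ on $\R^2\setminus\{0\}$. We require that $\chi_1$ vanish near $0$ and that $\chi_R(q)=\chi(Rq)$ for $R\ge2$, with $\chi$ supported in $\{\frac12\le|q|\le2\}$ and positive inside. In law,
\[
B=\sum_{R\le\e^{-5/4}}B_R+B_\infty,\qquad B_R=\varphi_R*\xi_R,\quad\hat\varphi_R=\hat\varphi\chi_R,
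\]
where the $\xi_R$ are independent white noises and $B_\infty$ collects the remaining scales. The potential of $B_R$ is $A_R*\xi_R$, with $\hat A_R=-iq^\perp\hat\varphi_R/|q|^2$. The functions $R^2\varphi_R(R\,\cdot)$ and $RA_R(R\,\cdot)$ are bounded in the Schwartz space.

Let $N=\e^{-2}\log^2\e$. We restrict the noises $\xi_R$ to $|y|\le N$ and cut $B_\infty$ off smoothly outside this disc. Then, on the whole plane,
\[
|A_R*\xi_R|\prec1,\qquad\|B_R\|_{C^1}\prec R^{-1},\qquad\|B_\infty\|_{C^1}\prec\e^{5/4}.
\]
The field changes negligibly in $|x|\le N/2$, and the truncated Hamiltonian has bounded propagation speed with overwhelming probability. By Duhamel's formula in the radial gauge, it suffices to prove Theorem \ref{T-main} for the truncated field. We use this field from now on.

An operator is \emph{localized} if its kernel is negligible outside $\cK\times\cK$, where $\cK=\{|x|\le K\e^{-2}\}$ for some fixed $K$. We put $\nn{Y}=\e^2\|Y\|_\HS$. Then $\nn{\Op_\e(a)}\to\|a\|_{L^2}$ for $a\in\cD$, and $\nn Y\lesssim\|Y\|$ for localized $Y$, up to a negligible error.

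\subsection{Rules of calculus}

We have $\Lambda(x,z)\Lambda(z,x')=\Lambda(x,x')e^{i\Phi}$, where $\Phi$ is the flux through the triangle $x',z,x$. Expanding $e^{i\Phi}$ gives the following rules.

(a) $H=\Op(h)+O_\prec(\e)$, and $\Op(a)\Op(a')=\Op(aa')+O_\prec(\e)$ for smooth symbols depending on $k$ and $\e^2x$. The errors have rapidly decaying kernels and involve finitely many derivatives of the symbols.

(b) By (a) and Duhamel's formula, $e^{-itH}=\Op(e^{-ith})+O_\prec(\e\la t\ra^C)$. So for $L\ge1$, and for $p\in C_c^\infty(\R)$ or $p(x)=(x-i)^{-1}$,
\[
p(L(H-E))=\Op\big(p(L(h-E))\big)+O_\prec(\e L^C).
\]
By finite propagation speed, the kernel of the left side is negligible at distances beyond $L\e^{-\tau}$, for any $\tau>0$. We say that it has \emph{range} $L$.

(c) A \emph{local form} is a matrix $F[B](x,x')=\Lambda(x,x')F_{x,x'}[B]$, where the $F_{x,x'}$ are deterministic linear functionals with
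\[
|F_{x,x'}[g]|\le C_n\la x-x'\ra^{-n}\sup_z\la z-x\ra^{-n}(|g|+|\nabla g|)(z)\qquad\text{for all }n.
\]
Let $Y$ be $\Op(\zeta)$, with $\zeta\in C^\infty(\T^2)$, or one of the velocities $\mathsf v_j=i[H,x_j]=\Op(v_j)+O_\prec(\e)$. Then $[H,Y]=\e F[B]+O_\prec(\e^2)$ for a local form $F$. For real $a\in\cD$,
\begin{equation}\label{F-comm}
i[H,\Op_\e(a)]=\e^2\Op_\e(v\cdot\nabla_Xa+b\,\partial_\cF a)+\e F_a[B]+O_\prec\big(\e^2\|B\|_{C^1}^2+\e^3\big),
\end{equation}
where the local form $F_a$ is self-adjoint and all terms are localized.

(d) Since $v\ne0$ on $\cF_E$, there are smooth symbols $c_j(k)$ with
\begin{equation}\label{F-ell}
1=\textstyle\sum_{j=1}^2\Op(c_j)\mathsf v_j+\Op(c_0)(H-E)+O_\prec(\e).
\end{equation}
The operators in \eqref{F-ell} obey the same bounds on polynomially weighted $\ell^2$ spaces.

(e) Put $\omega=\omega_{y,R}=\la(x-y)/R\ra^{-3}$. A family $Y_y$ has \emph{size} $\sigma$ at scale $R$ if $|Y_y(x,x')|\prec\sigma\la(x-y)/R\ra^{-n}\la x-x'\ra^{-n}$ for all $n$. Then $Y_y=\sigma\,\omega\,O_\prec(1)\,\omega$. As $\int\omega_{y,R}^2dy\lesssim R^2$, two families of sizes $\sigma$ and $\sigma'$ satisfy
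\begin{equation}\label{F-size}
\Big\|\int Y_yXY'_y\,dy\Big\|\prec\sigma\sigma'R^2\sup_y\|\omega X\omega\|.
\end{equation}
Let $\partial_y$ be the derivative with respect to $\xi_R(y)$. Then $V_y=\partial_yH$ has size $\e/R$, and $F_y=\e F[\varphi_R(\cdot-y)]$ has size $\e/R^2$.

\subsection{Local smoothing and the force}

Put $w=w_\eta=(|H-E|+\eta)^{1/2}$.

\begin{proposition}\label{P-ap}
For $c\e^2\le\eta\le1$ and every local form $F$,
\begin{equation}\label{F-ap}
\sup_{y,\,R\ge1}R^{-1}\|\omega_{y,R}^{1/2}w^{-1}\|^2\prec1,\qquad\|w^{-1}\e F[B]w^{-1}\|\prec\e\eta^{-1/2}.
\end{equation}
This holds uniformly for all the fields $\sum t_RB_R+B_\infty$ with $t_R\in[0,1]$.
\end{proposition}

We first add one weak independent piece to the field.

\begin{lemma}\label{L-piece}
Let $H'$, with weight $w'$, satisfy the first bound of \eqref{F-ap} with $1$ replaced by $K\ge1$. Let $H$ be obtained by adding to its field an independent copy of $tB_R$, where $t^2\e^2KR\le\e^{\tau}\eta$ for some $\tau>0$. Then $\|w'w^{-1}\|\prec1$ and
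\[
\|w^{-1}\e F[tB_R]w^{-1}\|\prec t\e\big(K/(R\eta)\big)^{1/2}+t^2\e^2/\eta .
\]
\end{lemma}

\begin{proof}
Condition on $H'$, and let $Y_y$ be a family of size $\sigma$ determined by $H'$. Both variances of $X=\int w'^{-1}Y_yw'^{-1}\xi_R(dy)$ are $\prec\sigma^2\cdot KR\cdot R^2/\eta$. By \eqref{F-NCK}, $\|X\|\prec\sigma(KR^3/\eta)^{1/2}$.

Now $H-H'$ is the integral of a family of size $t\e/R$, up to $O_\prec(t^2\e^2)$. So $\|w'^{-1}(H-H')w'^{-1}\|\le\frac14$ with overwhelming probability. A Neumann series then gives $\|w'G(E+i\eta')w'\|\le3$ for all $\eta'\ge\eta$. Since $w^{-2}\lesssim\int_\eta^C\Im G(E+i\eta')\,d\eta'/\eta'$, we obtain $\|w'w^{-1}\|^2\lesssim|\log\e|$.

Finally, replacing the phases in $\e F[tB_R]$ by those of $H'$ costs $O_\prec(t^2\e^2)$, and what remains is the integral of a family of size $t\e/R^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P-ap}]
Suppose that the first bound holds at some $\eta$, for the whole class of fields, with $1$ replaced by $K$.

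\emph{The force.} Write $t_RB_R$ as a sum of $m=\lceil\e^{-\tau}(1+\e^2KR/\eta)\rceil$ independent copies of $m^{-1/2}t_RB_R$. Removing one copy leaves a field of the class, so Lemma \ref{L-piece} applies to each copy. We add the resulting bounds over the copies and over the $O(|\log\e|)$ scales. As $\tau$ is arbitrary and $\|\e F[B_\infty]\|\prec\e^2$, we get
\begin{equation}\label{F-force}
\|w^{-1}\e F[B]w^{-1}\|\prec\e(K/\eta)^{1/2}+\e^2K/\eta.
\end{equation}

\emph{The Morawetz inequality.} Let $\varrho(x)=(R^2+|x-y|^2)^{1/2}$, so that $\nabla^2\varrho\ge R^{-1}\omega$ and $|\nabla^4\varrho|\lesssim R^{-3}\omega$. The operator $Y=i[\Op(h),\varrho]$ is bounded uniformly in $y$ and $R$. Apart from the flux factors, the kernel of $i[\Op(h),Y]$ is
\[
-\Lambda(x,x')\sum_{\alpha+\beta=x-x'}h_\alpha h_\beta\big(\varrho(x)+\varrho(x')-\varrho(x'+\alpha)-\varrho(x'+\beta)\big).
\]
The bracket equals $\alpha\cdot\nabla^2\varrho(\frac{x+x'}2)\beta$, up to fourth derivatives of $\varrho$. The operator $\sum\Op(v_i)\partial_{ij}\varrho\Op(v_j)$ has the same kernel to the same accuracy. Hence
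\[
i[H,Y]\ge R^{-1}\textstyle\sum_j\Op(v_j)\,\omega\Op(v_j)-CR^{-3}\omega+\e F[B]+O_\prec(\e^2),
\]
with a local form $F$ depending on $y$ and $R$. The field $B$ is negligible outside $|x|\le2N$. On this disc the forms $F$ can be approximated, to any fixed power of $\e$, by a family of polynomial cardinality. So \eqref{F-force} holds for all of them simultaneously.

Suppose that the right side of \eqref{F-force} is at most $2$. Let $\eta'\ge\eta$, and let $\psi$ be a unit vector in the range of $P_{\eta'}=1_{|H-E|\le\eta'}$. Then $|\la\psi,i[H,Y]\psi\ra|\lesssim\eta'$, and therefore
\[
\textstyle\sum_j\|\omega^{1/2}\Op(v_j)\psi\|^2\le CR^{-2}\|\omega^{1/2}\psi\|^2+O_\prec(R\eta').
\]
By \eqref{F-ell}, $\|\omega^{1/2}\psi\|^2\lesssim\sum_j\|\omega^{1/2}\Op(v_j)\psi\|^2+\eta'^2$. For $R$ above a fixed constant this gives $\|\omega^{1/2}P_{\eta'}\|^2\prec R\eta'$. Smaller $R$ follow by monotonicity. A dyadic sum over $\eta'$ yields the first bound of \eqref{F-ap} at $\eta$, now with $K=1$.

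\emph{Induction.} The first bound is trivial for $\eta=1$. If it holds at $\eta$, then it holds at $\e^\tau\eta$ with $K=\e^{-\tau}$. As long as $\e^\tau\eta\ge\e^{2-\tau}$, the preceding argument improves this to $K=1$. After finitely many steps, \eqref{F-ap} is proved for $\eta\ge\e^{2-\tau}$. Lowering $\eta$ to $c\e^2$ costs a factor $C\e^{-\tau}$, and $\tau$ is arbitrary.
\end{proof}

For $G=G(E\pm i\eta)$ we shall use repeatedly that $\|wGw\|\le\sqrt2$ and $\|wG\|\lesssim\eta^{-1/2}$. Together with \eqref{F-ap} they give
\begin{equation}\label{F-basic}
\|\omega^{1/2}G\omega^{1/2}\|\prec R,\qquad\|\omega^{1/2}G\|^2\prec R/\eta,\qquad\|w^{-1}[H,\mathsf v_j]w^{-1}\|\prec\e\eta^{-1/2}.
\end{equation}

\subsection{Absence of returns before the kinetic time}

\begin{lemma}\label{L-nr}
For $c\e^2\le\eta\le\eta'\le1$, uniformly in $y$,
\[
\big\|\omega\big(G(E+i\eta)-G(E+i\eta')\big)\omega\big\|\prec R\big(R\eta'+\e\eta^{-1/2}\big).
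\]
\end{lemma}

\begin{proof}
Let $G=G(E+i\eta)$. Then
\[
\mathsf v_jG^2=i[x_j-y_j,G]+G[H,\mathsf v_j]G^2 .
\]
Since $|x-y|\,\omega\le R\,\omega^{1/2}$, \eqref{F-basic} gives $\|\omega\mathsf v_jG^2\omega\|\prec R^2+R\e\eta^{-3/2}$. Also $\|\omega(H-E)G^2\omega\|\prec R$. By \eqref{F-ell}, $\|\omega G^2\omega\|\prec R^2+R\e\eta^{-3/2}$. It remains to integrate in $\eta$.
\end{proof}

\subsection{Velocity averaging}

Fix $L=\e^{-c_1}$, with $c_1>0$ so small that all errors $\e L^C$ below are $O(\e^{1/2})$. Let $\ell=L^{1/2}$. Let $\pi_\ell$ be the probability on $\Z^2$ proportional to a fixed bump function evaluated at $\beta/\ell$. For a function $g$ on $\Z^2$ put $g^\flat=g-\pi_\ell*g$.

\begin{lemma}\label{L-av}
There is $c_0>0$ such that, for $c\e^2\le\eta\le\e$ and $|\beta|\le L$, simultaneously for all $g,\psi\in\ell^2$,
\[
\|w^{-1}gU_\beta w^{-1}\|_\HS^2\prec\frac{\|g\|^2}\eta,\quad
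\|w^{-1}g^\flat U_\beta w^{-1}\|_\HS^2\prec\frac{\e^{c_0}\|g\|^2}\eta,\quad
\|w^{-1}\psi\|_{\ell^4}^4\prec\frac{\e^{c_0}\|\psi\|^4}\eta.
\]
\end{lemma}

\begin{proof}
The first bound follows from $\|w^{-1}\|^2\le1/\eta$ and $\|w^{-1}\delta_x\|\prec1$. Cutting into squares of side $r$ and using \eqref{F-ap}, we also see that
\begin{equation}\label{F-range}
\|Yw^{-1}\|^2_\HS\prec r\|Y\|_\HS^2\qquad\text{if $Y$ has range $r$},
\end{equation}
up to a negligible error.

Let $P=p(L(H-E))$, with $p\in C_c^\infty$ real and equal to $1$ on $[-1,1]$. In the second bound, the terms containing a factor $w^{-1}(1-P)$ contribute $\prec L\|g\|^2$. By \eqref{F-range}, the remaining term contributes $\prec L\eta^{-1}\|Pg^\flat U_\beta P\|_\HS^2$. Apply rule (b) to $P^2$ and to $U_\beta P^2U_\beta^*$. The phases cancel, and with $p_L=p(L(h-E))$ we get
\[
\|Pg^\flat U_\beta P\|^2_\HS=(2\pi)^{-4}\iint|\widehat{g^\flat}(q)|^2\,p_L(k)^2p_L(k+q)^2\,dk\,dq+O_\prec(\e L^C)\|g\|^2 .
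\]
Consider the functions $d_q(k)=(h(k+q)-h(k))/|q|$, $q\in[-\pi,\pi]^2$, together with their limits as $q\to0$. They form a compact family of analytic functions. By Hypothesis \ref{H-2}, none vanishes identically on a component of a Fermi curve. Their zeros on these curves thus have bounded order, and the length of $\{|d_q|\le t\}$ on a Fermi curve is $O(t^c)$, uniformly.

The $k$-integral above is therefore $O\big(L^{-1}\min(1,(L|q|)^{-c})\big)$. Since $|1-\hat\pi_\ell(q)|\lesssim\min(1,\ell|q|)$, the double integral is $O\big(L^{-1}(\ell/L)^c\big)\|g\|^2$. This proves the second bound.

For the third, let $\|\psi\|=1$ and $g=|w^{-1}\psi|^2$. Then
\[
\|g\|^2=\la\psi,w^{-1}g^\flat w^{-1}\psi\ra+\textstyle\sum_xg\,(\pi_\ell*g)\prec(\e^{c_0}/\eta)^{1/2}\|g\|+(\eta\ell)^{-1},
\]
because $\sum g\le1/\eta$, while $\pi_\ell*g\prec1/\ell$ by \eqref{F-ap}. The claim follows after decreasing $c_0$.
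\end{proof}

\section{The force due to long wavelengths}\label{S-4}

In this section $F$ is a localized self-adjoint local form, $R\le\e^{-5/4}$, and $\e^2\le\eta\le\e^{3/2}$. We put
\[
\gamma=R^{-1}+\e^{1/10}+\e\eta^{-1/2}.
\]
By \eqref{F-size}, the operator in the next lemma is $O_\prec(\e^2)$. A cancellation makes it smaller.

\begin{lemma}\label{L-Z}
For $G=G(E\pm i\eta)$, the operator $Z=\int F_yGV_y\,dy$ satisfies $\|Z\|\prec\e^2\gamma$.
\end{lemma}

\begin{proof}
By Lemma \ref{L-nr} and \eqref{F-size}, we may replace $\eta$ by $\eta'=\e^{1/10}/R$ in $G$. Up to families of sizes $\e/R^3$ and $\e/R^2$ respectively,
\[
F_y=\e F[1]\,\varphi_R(\cdot-y),\qquad V_y=-\e\textstyle\sum_jA_{R,j}(\cdot-y)\,\mathsf v_j .
\]
These errors contribute $O_\prec(\e^2/R)$. Write $G\circ\Phi$ for the matrix $G(x,x')\Phi(x-x')$. Then, to this accuracy,
\[
Z=-\e^2F[1]\textstyle\sum_j(G\circ\Phi_j)\mathsf v_j,\qquad\hat\Phi(q)=iq^\perp S(q)\chi_R(q)^2/|q|^2 .
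\]
For a Schwartz function $g$, a decomposition into blocks of side $R$ gives
\begin{equation}\label{F-Schur}
\|X\circ g(\cdot/R)\|\lesssim\sup_y\|\omega X\omega\|.
\end{equation}
So we may replace $S(q)$ by $S(0)$, again at a cost $O_\prec(\e^2/R)$. Since $\chi_R$ is radial, we then have $\Phi(\beta)=R^{-2}\beta^\perp g(\beta/R)$, with $g$ a Schwartz function. Commuting the Schur multiplier $g(\cdot/R)$ with right multiplication by $\mathsf v_j$ has the same cost. By \eqref{F-Schur}, it remains to bound $\e^2R^{-2}\|\omega\Omega\omega\|$, where
\[
\Omega=[x_1,G]\mathsf v_2-[x_2,G]\mathsf v_1=-iG\big(\mathsf v_1[G,\mathsf v_2]-\mathsf v_2[G,\mathsf v_1]+[\mathsf v_1,\mathsf v_2]G\big).
\]
Now $[G,\mathsf v_j]=-G[H,\mathsf v_j]G$ and $[\mathsf v_1,\mathsf v_2]=O_\prec(\e)$. By \eqref{F-basic}, $\|\omega\Omega\omega\|\prec R\e\eta'^{-3/2}$. Finally, $\e\eta'^{-3/2}/R=\e^{17/20}R^{1/2}\le\e^{1/10}$.
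\end{proof}

\begin{proposition}\label{P-low}
Let $\mathsf F=\e F[B_R]$, $D=\Im G(E+i\eta)$ and $\mathcal N=\Tr(\mathsf FD\mathsf FD)$. Then
\[
\eta\,\E\mathcal N\prec\frac{\eta}{\e^2R}+\gamma^2 .
\]
\end{proposition}

\begin{proof}
Write the first factor $\mathsf F$ as $\int F_y\,\xi_R(dy)$ and integrate by parts with \eqref{F-IBP}. There are three kinds of terms.

If $\partial_y$ falls on the second $\mathsf F$, it produces a family of size $\e/R^2$. Since $D\lesssim w^{-2}$, we have $\|\omega D^{1/2}\|^2\prec R$ and $\|\omega D^{1/2}\|^2_\HS\prec R^2$. The trace is thus $\prec\e^2R^{-4}\cdot R\cdot R^2$ for each $y$. The integral over $y$ gives $\e^{-2}/R$.

If $\partial_y$ falls on a factor $D$, we use $\partial_yG=-GV_yG$. We obtain $\Tr(ZG\mathsf FD)$, with $Z$ and $G$ as in Lemma \ref{L-Z}, and the complex conjugates of such terms. Now $|G|=(D/\eta)^{1/2}$, the operator $Z$ is localized, and $\|D^{1/2}1_\cK\|_\HS\prec\e^{-2}$. Hence
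\[
|\Tr(ZG\mathsf FD)|\le\|D^{1/2}Z\|_\HS\,\|G\mathsf FD^{1/2}\|_\HS\prec\gamma\,(\mathcal N/\eta)^{1/2}.
\]

If $\partial_y$ falls on the phases of $F_y$, we obtain $\Tr(Z'D\mathsf FD)$ with $Z'=\int\partial_yF_y\,dy=O_\prec(\e^2/R)$. This obeys the same bound.

Altogether $\E\mathcal N\prec\e^{-2}/R+\gamma(\E\mathcal N/\eta)^{1/2}$, which proves the claim.
\end{proof}

\section{The Green function at short distances}\label{S-5}

Fix $s>0$, and let $z=E+i\eta$ with $\eta=\e^2s/2$, and $G=G(z)$. Let $R_1$ be a dyadic number of order $\e^{-\delta_1}$, where $\delta_1>0$ is sufficiently small compared with $c_0$ and $c_1$. The free Green function is
\[
G^\circ_\beta(E)=(2\pi)^{-2}\int_{\T^2}e^{ik\cdot\beta}(h(k)-E-i0)^{-1}dk .
\]

\begin{proposition}\label{P-loc}
For $|\beta|\le R_1$,
\[
\Big(\e^4\sum_{x\in\cK}\E\,\big|G(x+\beta,x)-\Lambda(x+\beta,x)G^\circ_\beta(E)\big|^2\Big)^{1/2}\prec\la\beta\ra^CR_1^{-1/8}.
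\]
\end{proposition}

We prove this by averaging over the single scale $R_1$. Let $\E_1$ be the expectation over $\xi_{R_1}$, and $\bar G=\E_1G$. Let $H_r$ and $V^r_y$ be the values of $H$ and $V_y$ at $\xi_{R_1}=0$; the latter is defined for all $y\in\R^2$. Put
\[
\Gamma=\e^2R_1,\qquad\kappa=\e\Gamma^{-1/2}=R_1^{-1/2},\qquad G'=(H_r-E-i\Gamma)^{-1}.
\]
In the rest of this section, $\Op$, $U_\beta$ and $w=w_\Gamma$ refer to $H_r$. The results of Section \ref{S-3} apply to both $H$ and $H_r$.

\subsection{The self-energy}

Define the positivity preserving maps
\[
\cS X=\int_{\R^2}V^r_yXV^r_y\,dy,\qquad\mathcal AX=\sum_\beta\pi_\ell(\beta)U_\beta XU_\beta^*.
\]
Let $P=p(R_1(H_r-E))$, where $0\le p\le1$ is smooth, equals $1$ near $0$, and has sufficiently small support. Our self-energy is
\[
\Sigma=\mathcal A\cS\bar G+i\Gamma(1-P).
\]

\begin{lemma}\label{L-Sigma}
The operator $\Sigma$ has range $R_1$, and $\|\Sigma\|\prec\Gamma$. For $\zeta\in C^\infty(\T^2)$ we have $\|[\Op(\zeta),\Sigma]\|\prec\kappa\Gamma$. For every $\tau>0$, $\Im\Sigma\ge\e^\tau\Gamma$ with overwhelming probability.
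\end{lemma}

\begin{proof}
The first two claims follow from \eqref{F-size} and \eqref{F-basic}. Conjugation by $U_\alpha$ translates the weight $\pi_\ell$, up to flux errors of order $\e|\alpha|\ell$. So $\|[U_\alpha,\mathcal AX]\|\prec|\alpha|\ell^{-1}\|X\|$. With rule (b) for $P$, this gives the commutator bound.

By the spectral theorem, $\Im G\gtrsim\e^\tau\Im G(E+i\e^{2-\tau})$. By Lemma \ref{L-nr} and \eqref{F-size},
\[
\cS G(E+i\e^{2-\tau})=\cS G(E+i/L)+O_\prec\big(\Gamma(R_1/L+\e^{\tau/2})\big).
\]
By rules (a) and (b), $\Im\cS G(E+i/L)=\Gamma\Op(g)+O_\prec(\e^3L^C)$, where
\[
g(k)=\frac1{(2\pi)^2R_1}\int S(q)\chi_{R_1}(q)^2|\mm(k,q)|^2\,\Im\frac1{h(k+q)-E-i/L}\,dq\ \ge0 .
\]
Suppose that $|h(k)-E|\le c/R_1$. The curve $\{q:h(k+q)=E\}$ then crosses the annulus $|q|\sim1/R_1$ along arcs of length of order $1/R_1$, on which $q$ is almost orthogonal to $v(k)$. There $|\mm|^2\gtrsim R_1^2$. Since $S(0)>0$, we get $g(k)\gtrsim1$.

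Thus $g+1-p(R_1(h-E))\ge c>0$ on $\T^2$. Quantizing the square root of this symbol gives $\Op(g)+1-P\ge c/2$. Since $\mathcal A\Op(g)=\Op(g)+O_\prec(\e L^C)$, the last claim follows by applying $\E_1$ and $\mathcal A$.
\end{proof}

Let $M=(H_r-z-\Sigma)^{-1}$ and $Y=\Sigma+z-E-i\Gamma$. By Lemma \ref{L-Sigma}, $\|M\|\prec1/\Gamma$. From $M=G'+G'YG'+G'YMYG'$ we deduce $\|wMw\|\prec1$.

\subsection{Damped waves do not return}

\begin{lemma}\label{L-one}
If $|x-x'|\le R_1$, then $|M(x,x')-G'(x,x')|\prec R_1^{-1/8}$.
\end{lemma}

\begin{proof}
The difference is $\la M^*\delta_x,YG'\delta_{x'}\ra$. Both vectors have norm $\prec\Gamma^{-1/2}$, and $\|Y\|\prec\Gamma$. We show that they live on opposite sides of the source.

Insert a fixed smooth partition of unity $\zeta(k)$ between $G'$ and $\delta_{x'}$. The element which vanishes near $\cF_E$ is divisible by $h-E$, and contributes $O_\prec(\kappa)$. For each other element choose a real $\tilde\zeta$, equal to $1$ on ${\rm supp}\,\zeta$, and a unit vector $e$ with $v\cdot e>c$ on ${\rm supp}\,\tilde\zeta$.

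Let $\cL_+=H_r-E-i\Gamma$ and $\cL_-=(H_r-z-\Sigma)^*$. By \eqref{F-ap} and Lemma \ref{L-Sigma}, $\|w^{-1}[\cL_\pm,\Op(\tilde\zeta)]w^{-1}\|\prec\kappa$. Up to $O_\prec(\kappa)$, the contribution of $\zeta$ is therefore $\la\psi_-,Y\psi_+\ra$, where
\[
\psi_+=\Op(\tilde\zeta)G'\Op(\zeta)\delta_{x'},\qquad\psi_-=\Op(\tilde\zeta)M^*\delta_x .
\]
Moreover $\|w\psi_\pm\|\prec1$, and $\cL_\pm\psi_\pm=f_\pm+r_\pm$ with $\|w^{-1}r_\pm\|\prec\kappa$. The sources $f_+$ and $f_-$ decay rapidly away from $x'$ and $x$ respectively.

Put $\lambda=\kappa^{1/2}$ and $d=\lambda/\Gamma$. Let $u=e\cdot(\cdot-x)$, and consider the weights $m_\pm=(\lambda+e^{\pm u/d})^{-1}$. We estimate $\Im\la m_\pm\psi_\pm,\cL_\pm\psi_\pm\ra$ in two ways.

First, $\|m_\pm\|\le\lambda^{-1}$ and $\|[H_r,m_\pm]\|\lesssim\Gamma\lambda^{-2}$. Hence $\|w^2m_\pm w^{-2}\|\lesssim\lambda^{-2}$, and by interpolation $\|wm_\pm w^{-1}\|\lesssim\lambda^{-3/2}$. So $r_\pm$ contributes $\prec\kappa\lambda^{-3/2}\le1$. The source $f_\pm$ contributes $\prec1$, because $m_\pm\lesssim1$ near $x$ and $|\psi_\pm|\prec1$ pointwise.

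Second, $i[H_r,m_\pm]$ equals $\mp|m_\pm'|^{1/2}\Op(v\cdot e)|m_\pm'|^{1/2}$ up to $O_\prec(\e\Gamma\lambda^{-2})$, and $\Op(v\cdot e)\ge c$ on the range of $\Op(\tilde\zeta)$ up to an error of order $\e$. The commutator of $m_\pm^{1/2}$ with $\Sigma$ is $O_\prec(\Gamma^2R_1^C)$. As $\|\psi_\pm\|^2\prec1/\Gamma$, all these errors contribute $o(1)$. The commutator term and the damping term have the same sign. Using the lower bound on $\Im\Sigma$, we conclude that
\[
\la\psi_\pm,(|m_\pm'|+\Gamma m_\pm)\psi_\pm\ra\prec1 .
\]
Now $|m_\pm'|+\Gamma m_\pm\gtrsim\Gamma/\lambda$ where $\pm u\le2d$. Hence $\|1_{\pm u\le2d}\,\psi_\pm\|^2\prec\lambda/\Gamma$. Since $Y$ has range $R_1\ll d$, we obtain $|\la\psi_-,Y\psi_+\ra|\prec\lambda^{1/2}=R_1^{-1/8}$.
\end{proof}

\subsection{Proof of Proposition \ref{P-loc}}

\emph{Concentration.} We have $\partial_yG(x,x')=-\la G^*\delta_x,V_yG\delta_{x'}\ra$. The $\ell^4$ bound of Lemma \ref{L-av}, applied to $H$, gives
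\[
\int|\partial_yG(x,x')|^2dy\prec\e^2R_1^2\,\|G^*\delta_x\|_{\ell^4}^2\|G\delta_{x'}\|_{\ell^4}^2\prec\e^{c_0}R_1^2 .
\]
By \eqref{F-Poinc}, the entries of $G-\bar G$ are $\prec\e^{c_0/2}R_1$.

\emph{The self-consistent equation.} We have $H-H_r=\int_{|y|\le N}V^r_y\,\xi_{R_1}(dy)+O_\prec(\e^2)$. Let $\cS_N$ be $\cS$ with the integral restricted to $|y|\le N$. Integration by parts in $(H-z)G=1$ gives
\begin{gather*}
\bar G-M=M\,\E_1[XG],\\
X=\cS_N(G-\bar G)+(\cS_N-\cS)\bar G+(1-\mathcal A)\cS\bar G-i\Gamma(1-P)+O_\prec(\e^2).
\end{gather*}
We examine the entries $(x+\beta,x)$ with $x\in\cK$. Recall that $\|M^*\delta_{x+\beta}\|\prec\Gamma^{-1/2}$ and $\|G\delta_x\|\prec\e^{-1}$. Thus a term of $X$ of norm $\e^2t$ contributes $\prec\kappa t$.

The first term of $X$ contributes $\prec\e^{c_0/2}R_1^C$, and the last one $\prec\kappa$. The second term is negligible, since $G\delta_x$ decays exponentially on the scale $\e^{-2}\ll N$. The fourth contributes $\prec\e R_1^C$, because $\|(1-P)M^*\delta_{x+\beta}\|\prec R_1^{1/2}$.

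For the third term, write $\cS\bar G=\sum_\alpha g_\alpha U_\alpha$. The functions $g_\alpha$ satisfy $|g_\alpha|\prec\e^2R_1^C\la\alpha/R_1\ra^{-n}$. At a negligible cost we restrict them to $|x|\le N$, so that $\|g_\alpha\|\prec R_1^C\la\alpha/R_1\ra^{-n}$. Up to flux errors $O_\prec(\e^3L^C)$, the third term is then $X_3=\sum_\alpha g_\alpha^\flat U_\alpha$.

Lemma \ref{L-piece}, applied to the whole of $B_{R_1}$ at the energy scale $\e^{-\tau}\Gamma$, gives $\|w\bar Gw\|\prec R_1$. For any $g$ with $\|g\|=1$, Lemma \ref{L-av} now yields
\[
|\Tr(gU_{-\beta}MX_3\bar G)|\le\|w^{-1}gU_{-\beta}w^{-1}\|_\HS\|wMw\|\,\|w^{-1}X_3w^{-1}\|_\HS\|w\bar Gw\|\prec\e^{-2}\e^{c_0/2}R_1^C .
\]
By duality, the same bound holds for the $\ell^2$ norm of $x\mapsto(MX_3\bar G)(x+\beta,x)$. For small $\delta_1$, we have shown that $G-M$ is $\prec\kappa$ in the mean square sense of the proposition.

\emph{Comparison with the free operator.} By Lemma \ref{L-one} we may replace $M$ by $G'$. By Lemma \ref{L-nr}, with $R=\la\beta\ra$, we may replace $G'$ by $(H_r-E-i/L)^{-1}$. The error is $\prec\la\beta\ra^2(1/L+\kappa)$. Rule (b), and the smoothness of the spectral density of $h$ in $I$, show that the resulting entry is $\Lambda(x+\beta,x) G^\circ_\beta(E)+O_\prec(\la\beta\ra^C/L)$. \qed

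\section{Proof of Theorem \ref{T-main}}\label{S-6}

Let $R_0$ be a dyadic number of order $\e^{-\delta_0}$, with $\delta_0>0$ sufficiently small compared with $\delta_1$. Put $B_\hi=\sum_{R\le R_0}B_R$ and $B_\lo=B-B_\hi$. The label ``lo'' indicates that $B_\hi$ has been set to zero, and $\E_\hi$ is the expectation over $B_\hi$.

Fix $s>0$ and $a,f\in\cD$, with $a$ real. Put $\mathbf a=\Op^\lo_\e(a)$ and $\rho=\Op_\e^\lo(f)$. These operators are independent of $B_\hi$, and differ from $\Op_\e(a)$ and $\Op_\e(f)$ by $O_\prec(\e)$. The Laplace transform of the evolved state is
\[
u_0=\int_0^\infty e^{-st}e^{-itH/\e^2}\rho\,e^{itH/\e^2}dt=(s+i\e^{-2}{\rm ad}_H)^{-1}\rho .
\]
Below, $o(1)$ denotes convergence to zero in $L^1(\mathbb P)$.

\subsection{The energy representation}

Let $\theta\in C_c^\infty(I)$ be real and equal to $1$ near the values of $h$ on the supports of $a$ and $f$. With $z=E+i\e^2s/2$ and $G=G(z)$, put
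\[
u=\frac{\e^2}{2\pi}\int\theta(E)\,G\rho G^*\,dE .
\]
In the joint spectral representation of left and right multiplication by $H$ on Hilbert--Schmidt operators, $u$ is obtained from $\rho$ by the multiplier
\[
K(\alpha,\alpha')=\frac{\Theta(\alpha)+\overline{\Theta(\alpha')}}{s+i\e^{-2}(\alpha-\alpha')},\qquad\Theta(\alpha)=\frac1{2\pi i}\int\frac{\theta(E)\,dE}{\alpha-z}.
\]
The numerator is bounded and equals $\theta(\alpha)+O(|\alpha-\alpha'|+\e^2)$. By rules (a) and (b), $\nn{[H,\rho]}$ and $\nn{(1-\theta(H))\rho}$ are $o(1)$. Hence $\nn{u-u_0}=o(1)$ and, writing $\la Y\ra_u=\e^4\Tr(Yu)$,
\begin{equation}\label{F-weak}
s\la\mathbf a\ra_u-\e^{-2}\la i[H,\mathbf a]\ra_u=\la a,f\ra+o(1).
\end{equation}
Note that $|\la Y\ra_u|\lesssim\nn Y$.

\subsection{Long wavelengths}

By \eqref{F-comm},
\begin{equation}\label{F-lo}
i[H^\lo,\mathbf a]=\e^2\Op^\lo_\e(v\cdot\nabla_Xa+b\,\partial_\cF a)+\sum_{R_0<R\le\e^{-5/4}}\e F_a[B_R]+O_\prec(\e^2/R_0).
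\end{equation}
We have restored the full phases in $F_a$, and absorbed $B_\infty$ in the localized remainder.

Let $\mathsf F=\e F_a[B_R]$, and take $\eta=\e^{2-\delta_0/2}$ in Proposition \ref{P-low}. Let $I'\subset I''$ be nested compact neighbourhoods of ${\rm supp}\,\theta$ in $I$. If neither $\alpha$ nor $\alpha'$ is in $I'$, then $|K|\lesssim\e^2$. Otherwise
\[
|K(\alpha,\alpha')|^2\lesssim\frac{\eta^2}{\eta^2+(\alpha-\alpha')^2}\lesssim\eta\int_{I''}\Im\frac1{\alpha-E-i\eta}\,\Im\frac1{\alpha'-E-i\eta}\,dE.
\]
Since $\|\rho\|_\HS\lesssim\e^{-2}$ and $\|\mathsf F\|_\HS\prec\e^{-1}$, the Cauchy--Schwarz inequality and Proposition \ref{P-low} give
\[
\E\,\e^{-2}|\la\mathsf F\ra_u|\lesssim\Big(\eta\int_{I''}\E\mathcal N\,dE\Big)^{1/2}+\e^2\,\E\|\mathsf F\|_\HS\prec\e^{\delta_0/4}.
\]
There are $O(|\log\e|)$ scales. So only the first term of \eqref{F-lo} survives in \eqref{F-weak}.

\subsection{Short wavelengths}

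Expanding \eqref{F-H} gives
\[
H-H^\lo=W_1+W_2+O_\prec(\e^2/R_0).
\]
Here $W_n$ is $\e^n\Lambda^\lo$ times a kernel of degree $n$ in the noises $\xi_R$, $R\le R_0$, which does not otherwise depend on $B_\lo$. The remainder contributes $o(1)$ to \eqref{F-weak}. So does $\E_\hi W_2$. Indeed, near $\cK$ this operator is $\e^2$ times the quantization of a symbol independent of $x$, so its commutator with $\mathbf a$ is $O_\prec(\e^3)$.

From now on, an integral over $y$ includes the sum over $R\le R_0$. Let $V^0_y=\partial_yW_1$ and $C_y=i[V^0_y,\mathbf a]$. Apply \eqref{F-IBP} to $W_1$ and $W_2-\E_\hi W_2$, and recall that $\rho$ is independent of $B_\hi$. We get
\begin{equation}\label{F-hi}
\E_\hi\Tr\big(i[W_1+W_2-\E_\hi W_2,\mathbf a]\,G\rho G^*\big)=-\E_\hi\Tr\big((Z+Z^*)G\rho G^*\big),
\end{equation}
where $Z=\int C_yGV_y^0\,dy+O_\prec(\e^3R_0^C)$ is localized and has range $R_0$. For any operator $Y$ with these two properties, \eqref{F-range} and $\|G\rho\|_\HS\prec\e^{-3}$ give
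\begin{equation}\label{F-err}
\e^4|\Tr(YG\rho G^*)|\le\e^4\|G^*Y\|_\HS\|G\rho\|_\HS\prec R_0\,\e^{-2}\nn Y .
\end{equation}
Let $Z^\circ$ be obtained from $\int C_yGV_y^0\,dy$ by replacing $G(x,x')$ with $\Lambda^\lo(x,x')G^\circ_{x-x'}(E)$. By Proposition \ref{P-loc}, $(\E\nn{Z-Z^\circ}^2)^{1/2}\prec\e^2R_0^CR_1^{-1/8}$. For small $\delta_0$, \eqref{F-err} allows us to replace $Z$ by $Z^\circ$.

The operator $Z^\circ$ can be computed by the symbol calculus, with an error $O_\prec(\e^3R_0^C)$. Let $S_\hi=S\sum_{R\le R_0}\chi_R^2$. The symbol of $Z^\circ$ is
\[
\frac{i\e^2}{(2\pi)^2}\int S_\hi(q)|\mm(k,q)|^2\,\frac{a(X,k+q)-a(X,k)}{h(k+q)-E-i0}\,dq .
\]
The principal values cancel in $Z^\circ+Z^{\circ*}$, so $-(Z^\circ+Z^{\circ*})$ has the symbol $\e^2\cQ^E_\hi a$. Here $\cQ_\hi$ is \eqref{F-Q} with $S_\hi$ in place of $S$, and $\cQ_\hi^E$ has in addition $\delta(h(k+q)-E)$ in place of $\delta(h(k+q)-h(k))$.

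For $E\in{\rm supp}\,\theta$ we have $\cQ^E_\hi a-\cQ_\hi a=(h-E)r$, with a smooth symbol $r$ whose seminorms are $O(R_0^C)$. After quantization, the factor $H-z$ cancels $G$ in \eqref{F-hi}, so this difference contributes $O_\prec(\e R_0^C)$ to \eqref{F-weak}. Finally $\cQ_\hi a\to\cQ a$ uniformly, by Appendix \ref{A-B}.

Put $J(a)=\e^4\Tr(\Op_\e^\lo(a)u_0)$. Combining \eqref{F-weak}, \eqref{F-lo} and \eqref{F-hi}, we have proved that
\begin{equation}\label{F-J}
\E_\hi J\big((s-\cB)a\big)=\la a,f\ra+o(1).
\end{equation}

\subsection{Conclusion}

Duhamel's formula gives $\|\partial_yu_0\|_1\lesssim\e^{-2}\|V_y\|_1\|\rho\|\prec\e^{-1}R_0$ in trace norm. By \eqref{F-Poinc}, the conditional variance of $J(a)$ is $\prec\e^8\cdot\e^{-2}R_0^2\cdot N^2\prec\e^2R_0^2$. We may therefore drop $\E_\hi$ in \eqref{F-J}.

By Proposition \ref{P-B}, $(s-\cB)\cD$ is dense in $L^2$. Since $|J(a)|\le s^{-1}\nn{\mathbf a}\,\nn\rho$, it follows that $J(a)\to\la(s-\cB)^{-1}a,f\ra$ in probability for all real $a\in\cD$. This extends to complex $a$ by linearity. We have thus proved the convergence of the Laplace transforms of the two functions in Theorem \ref{T-main}.

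By polarization we may take $a=f$. The trace in the theorem is then the Fourier transform of a positive random measure, whose total mass tends to $\|f\|^2$. Every sequence $\e\to0$ has a subsequence along which the Laplace transforms converge almost surely for all rational $s>0$. Any vague limit of the measures then has Fourier transform $\la e^{t\cB}f,f\ra$ for $t\ge0$, and so has mass $\|f\|^2$. No mass is lost, the convergence is weak, and the Fourier transforms converge locally uniformly. This proves uniform convergence on $[0,T]$ in probability. The traces are bounded by a constant, so the convergence also holds in mean. \qed

\section{The periodic Schr\"odinger operator}\label{S-7}

The reduction to Hypothesis \ref{H-1} uses Nenciu's gauge covariant perturbation theory \cite{N02}. We include the short argument.

\begin{lemma}\label{L-red}
There is a matrix $H$ as in Hypothesis \ref{H-1}, with band function $h$, and an operator $\cJ:\ell^2(\Z^2)\to D(\mathsf H)$ with exponentially localized columns, such that for small $t=\|\BB\|_{C^1}$,
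\[
\cJ=\cJ_0+O(t),\qquad\cJ^*\cJ=1+O(t^3),\qquad\mathsf H\cJ=\cJ H+O(t^3).
\]
\end{lemma}

\begin{proof}
We look for $\cJ\delta_x$ in the form $\Lambda(\cdot,x)$ times a sum of exponentially decaying $H^2$ functions centred at $x$. These functions have degrees $0$, $1$ and $2$ in $\BB$, and depend on it covariantly under lattice translations. We have
\[
(-i\nabla-\mathsf A)\Lambda(\cdot,x)=\Lambda(\cdot,x)(-i\nabla-\mathsf A_x),
\]
where $\mathsf A_x$ is the radial gauge potential centred at $x$. It is linear in $\BB$ and grows linearly. Products of phases produce fluxes through triangles. So $\mathsf H\cJ-\cJ H$ and $\cJ^*\cJ$ have expansions of the same type, with remainders $O(t^3)$.

Start from $\cJ_0$ and $\Op(h)$; then $\mathsf H\cJ-\cJ H$ has no term of degree $0$. Suppose that its lowest term has degree $n\in\{1,2\}$, and let $Y$ be that term with the phases removed. Mark zero-field operators by $^\circ$, and let $P^\circ=\cJ_0^\circ\cJ_0^{\circ*}$. The equation
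\[
\mathsf H^\circ X-X\Op^\circ(h)=-(1-P^\circ)Y
\]
is solved by a contour integral of $(\mathsf H^\circ-\zeta)^{-1}(1-P^\circ)Y(\Op^\circ(h)-\zeta)^{-1}$ around the band. By the Combes--Thomas estimate, $X$ decays exponentially. Restore the phases, and add $X$ to $\cJ$ and $\cJ_0^{\circ*}Y$ to $H$. This removes the term of degree $n$.

After two steps, multiply $\cJ$ by the Taylor polynomial of degree two of $(\cJ^*\cJ)^{-1/2}$ at $1$. Then take for $H$ the terms of degree at most two of the Hermitian matrix $\cJ^*\mathsf H\cJ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-Sch}]
Apply Lemma \ref{L-red} to the truncated field, for which $\|\BB\|_{C^1}\prec\e$. For $t\le T\e^{-2}$, the columns of $\cJ e^{-itH}\Op_\e(f)$ are negligible outside $|x|\le N/2$. Inside this disc, the true and the truncated Schr\"odinger operators agree up to a negligible error, in the radial gauge. By Duhamel's formula,
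\[
e^{-it\mathsf H}\cJ1_\cK=\cJ e^{-itH}1_\cK+O_\prec(\e^3\cdot\e^{-2}),
\]
where $\cK$ contains the support of $\Op_\e(f)$ up to negligible tails. Since $\cJ-\cJ_0$ and $\cJ^*\cJ-1$ are $O_\prec(\e)$, the traces in the two theorems differ by $O_\prec(\e)$. Theorem \ref{T-main} applies.

It remains to identify $\mm$. Take the first-order part of $\mathsf H\cJ=\cJ H$ in the field $e^{iq\cdot z}$, with the potential $A_q=-iq^\perp|q|^{-2}e^{iq\cdot z}$. Evaluate it between the plane wave $k$ and the Bloch wave $\Psi_{k+q}$. The first-order part of $\cJ$ appears with the factor $h(k+q)-h(k)$, which vanishes on the energy shell. There, $\mm(k,q)$ is the matrix element of $2iA_q\cdot\nabla$, as claimed.
\end{proof}

\appendix

\section{Gaussian tools}

Let $\xi$ be white noise and $\partial_y$ the corresponding Malliavin derivative. For smooth functionals with finite moments \cite{Nu},
\begin{equation}\label{F-IBP}
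\E\Big[X\int g(y)\xi(dy)\Big]=\int g(y)\,\E\,\partial_yX\,dy,\qquad\E\big[X(Q-\E Q)\big]=\tfrac12\int\E[\partial_yQ\,\partial_yX]\,dy,
\end{equation}
where $Q$ is a quadratic form in $\xi$. For $n\ge2$ one has the Poincar\'e inequality \cite{Pi86}
\begin{equation}\label{F-Poinc}
\|X-\E X\|_{L^n}\le C\sqrt n\,\Big\|\Big(\int|\partial_yX|^2dy\Big)^{1/2}\Big\|_{L^n}.
\end{equation}
Let $X=\int X_y\,\xi(dy)$ with deterministic operators $X_y$. The non-commutative Khintchine inequality \cite{LP}, \cite[Section 9.8]{Pi03} states that, in the Schatten norm of order $n\ge2$,
\[
(\E\|X\|_n^n)^{1/n}\le C\sqrt n\,\Big(\big\|({\textstyle\int}X_yX_y^*dy)^{1/2}\big\|_n+\big\|({\textstyle\int}X_y^*X_y\,dy)^{1/2}\big\|_n\Big).
\]
In our applications $\int\|X_y\|_\HS^2dy\le\e^{-C}$, because the noise is truncated. Taking $n$ large, we find, up to a negligible error,
\begin{equation}\label{F-NCK}
\|X\|\prec\big\|{\textstyle\int}X_yX_y^*dy\big\|^{1/2}+\big\|{\textstyle\int}X_y^*X_y\,dy\big\|^{1/2}.
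\end{equation}

\section{The limit equation}\label{A-B}

We prove Proposition \ref{P-B}. Parametrize each component of $\cF_E$ by the time $\vartheta$ of the flow of $\partial_\cF$. Then $\delta(h(k')-E)\,dk'=d\vartheta'$. The kernel of $\cQ$ is non-negative and symmetric, and it is smooth except for the term with $q\to0$. In that term, $q=k(\vartheta')-k(\vartheta)$ is $\vartheta'-\vartheta$ times a smooth vector which equals $(v_2,-v_1)$ on the diagonal. Therefore
\[
\frac1{2\pi}S(q)|\mm(k,q)|^2=\frac{S(0)}{2\pi}\,\frac{c(\vartheta,\vartheta')}{(\vartheta-\vartheta')^2},
\]
where $c$ is smooth, symmetric and equal to $1$ on the diagonal. It follows that $c=1+O((\vartheta-\vartheta')^2)$. The operator
\[
a\mapsto{\rm p.v.}\!\int\frac{a(\vartheta')-a(\vartheta)}{(\vartheta-\vartheta')^{2}}\,d\vartheta'
\]
is $-\pi|\partial_\vartheta|$, which proves the first claim. Everything depends smoothly on $E$, so $\cB\cD\subset\cD$.

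A radial cut-off at $|q|\sim1/R_0$ is symmetric in $\vartheta'-\vartheta$ up to a relative error $O(1/R_0)$. Hence $\cQ_\hi a-\cQ a=O(1/R_0)$ uniformly, as used in Section \ref{S-6}.

The operator $\cQ$ is symmetric and non-positive, and the other two terms of $\cB$ are antisymmetric. So $\cB$ is dissipative. After a Fourier transform in $X$, with dual variable $p$, the operator $s-\cB$ becomes
\[
s-ip\cdot v-b\,\partial_\cF-\cQ
\]
on each $\cF_E$. This operator is elliptic of order one, because $S(0)>0$. For $s>0$ it and its adjoint are injective, so it is invertible, and its inverse depends smoothly on $(p,E)$. If the transform of $f$ belongs to $\cD$, the solution $a$ of $(s-\cB)a=f$ is thus smooth, rapidly decreasing in $X$, and compactly supported in energy. Cutting $a$ off at large $|X|$ shows that $(s-\cB)\cD$ is dense. The Lumer--Phillips theorem completes the proof. \qed

\end{document}
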